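\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sech}{sech}

\title[Willmore flow and circle symmetry]{Infinite time neck pinch singularities in Willmore flow with circle symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Willmore flow of spheres and tori of revolution in $\R^3$ near a doubly covered round sphere. In both topologies we find flows, with energy arbitrarily close to $8\pi$, which are smooth for all time but become singular as $t\to\infty$. They tend to the unit sphere with multiplicity two while $m\in\{1,2\}$ catenoidal necks close, and their curvature grows like $\exp((1+o(1))\sqrt{6mt})$. Thus long-time existence does not imply convergence for the Willmore flow. The spheres also confirm a conjecture of M\"ader-Baumdicker and Seidel on avoidable singularities.
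\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context}

The Willmore energy of an immersion $f:\Sigma\to\R^3$ of a closed surface is $\W(f)=\frac14\int H^2\,dA$, where $H$ is the sum of the principal curvatures. The \emph{Willmore flow} is
\begin{equation}\label{eq:flow}
\partial_tf=-V\nu,\qquad V=\Delta H+|A^\circ|^2H,
\end{equation}
where $\nu$ is a unit normal and $A^\circ$ is the trace-free part of the second fundamental form $A$. Kuwert and Sch\"atzle \cite{KS01,KS02,KS04} proved that a sphere with $\W\le 8\pi$ flows for all time and converges to a round sphere. Dall'Acqua, M\"uller, Sch\"atzle and Spener \cite{DMSS} proved long-time existence and convergence for tori of revolution under the same bound.

Above $8\pi$ convergence can fail. Following numerical work of Mayer and Simonett \cite{MS}, Blatt \cite{Blatt} proved this for certain spheres of revolution. Tori were treated in \cite{DMSS,DMRS}, and spheres without symmetry by M\"ader-Baumdicker and Seidel \cite{MBS}. These results rest on topological obstructions to convergence, and they leave open whether the singularity forms in finite or in infinite time; see \cite[Theorem 1.4]{DMSS} and \cite[\S1.4]{MBS}. In particular, it has not been known whether a Willmore flow which exists for all time must converge. By Chill, Fa\v sangov\'a and Sch\"atzle \cite{CFS}, it does converge if it has a compact blow-up.

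In this article we show that singularities at infinite time do occur, and we determine the rate at which they form in our examples. For second order flows, related phenomena were found by Chen and Sun \cite{CS} for mean curvature flow, and by Su, Tsai and Wood \cite{STW} and Lee and Tsai \cite{LT} for Lagrangian mean curvature flow. The unweighted elastic flow of curves in the hyperbolic plane is always immortal, and M\"uller and Spener \cite{MSp} showed that it need not converge. For the Willmore flow the long-time existence is the main difficulty.

\subsection{Main results}

Throughout, $\Sigma$ is a sphere or a torus. We set $m=1$ for the sphere and $m=2$ for the torus.

\begin{theorem}[Infinite time neck pinches]\label{thm:main}
For every $\varepsilon>0$ there is a smooth surface of revolution $f_0:\Sigma\to\R^3$ with $\W(f_0)<8\pi+\varepsilon$ whose Willmore flow $f_t$ has the following properties.
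\begin{itemize}
\item[(a)] The flow exists and is smooth for all $t\in[0,\infty)$.
\item[(b)] As $t\to\infty$, $f_t$ converges to the unit sphere with multiplicity two. The convergence holds as varifolds, and smoothly away from the axis.
\item[(c)] At $m$ of the two poles of this sphere a neck forms which, after translation and dilation, converges smoothly on compact sets to a catenoid.
\item[(d)] We have
\[
\lim_{t\to\infty}\frac{\log\max_\Sigma|A|}{\sqrt t}=\sqrt{6m},\qquad
\lim_{t\to\infty}\frac{\log(\W(f_t)-8\pi)}{\sqrt t}=-2\sqrt{6m}.
\]
\end{itemize}
\end{theorem}

By the convergence theorems quoted above, the number $8\pi$ cannot be lowered. Our second result shows that these flows are not isolated.

\begin{theorem}[Abundance]\label{thm:many}
Let $\varepsilon>0$.
\begin{itemize}
\item[(a)] There is a path of surfaces of revolution with $\W<8\pi+\varepsilon$ such that every path of surfaces of revolution sufficiently close to it in $C^\infty$ contains a surface which, up to translation and dilation, is as in Theorem \ref{thm:main}.
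\item[(b)] Consider the tori of revolution whose profile curve $(r,z):\R/\mathbb Z\to\R^2$ satisfies $r(u+\frac12)=r(u)$ and $z(u+\frac12)=-z(u)$. A non-empty open set of these is, up to dilation, as in Theorem \ref{thm:main}.
\end{itemize}
\end{theorem}

In \cite[\S1.4]{MBS} the flow from a sphere $f_0$ is said to develop a singularity if it does not converge smoothly to a Willmore sphere. The singularity is \emph{avoidable} if some regular homotopy leads from $f_0$ to a smooth Willmore sphere through immersions of energy less than $\W(f_0)$. The following is conjectured there.

\begin{corollary}[Avoidable singularities]\label{cor:avoid}
There is an immersed sphere with $\W\le12\pi$ whose Willmore flow develops an avoidable singularity. Its energy may be taken arbitrarily close to $8\pi$.
\end{corollary}

\begin{remark}
We make no claim about finite time singularities, or about perturbations which break the circle symmetry.
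\end{remark}

The strategy comes from the work of Lotay and Oliveira \cite{LO} on circle-invariant Lagrangian mean curvature flow. They pass to a flow of planar curves which degenerates at the fixed points of the action. They then monitor a neck through the area of a disk bounded by the curve, for whose time derivative there is an exact formula. In their unstable case this derivative is bounded above by a negative constant, so the neck pinches in finite time.

We use the same device to keep a neck open. Our curves bound two thin disks of opposite orientation, and we follow two weighted signed areas $a$ and $b$ of these disks. Their derivatives are given by an exact formula which concentrates at the necks. To leading order it reads
\[
\dot a=\frac{m\,a}{\log(1/b)},\qquad \dot b=-\frac{3m\,b}{\log(1/b)} .
\]
Hence $b$ tends to zero, but not in finite time. There is no maximum principle here, so the barriers of \cite{LO} are unavailable. Instead we prove that the condition $\W-8\pi\ll b^2$ is preserved by the flow and that it fixes the size of the necks. The growing quantity $a/b$ is handled by a shooting argument of Wa\.zewski type.

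We also use three classical tools: the relation between surfaces of revolution and hyperbolic elastic curves \cite{LS}, Bryant's conformal Gauss map \cite{Bryant}, and Simon's identity \cite{Simon} behind the Li--Yau inequality \cite{LY}, of which Lemma \ref{lem:squares} is a symmetric form. Figure-eight curves whose energy tends to the Li--Yau bound already appear in \cite{MSp}.

\section{Surfaces of revolution}

\subsection{Profile curves}

Give $\mathbb H=\{(r,z):r>0\}$ the hyperbolic metric $r^{-2}(dr^2+dz^2)$ and the orientation $dr\wedge dz$. Our surfaces arise by rotating an oriented immersed curve $\gamma$ in $\mathbb H$ about the $z$-axis. For a torus $\gamma$ is closed. For a sphere both ends of $\gamma$ tend to points of the axis, where the surface is smooth.

Let $s$ be hyperbolic arclength and $'=\partial_s$. Write $(r',z')=r(\cos\theta,\sin\theta)$ and $\nu=(-\sin\theta,\cos\theta)$. The induced metric is $r^2(ds^2+d\phi^2)$, the principal curvatures are $\theta'/r$ and $\sin\theta/r$, and the hyperbolic curvature of $\gamma$ is $\kappa=\theta'-\sin\theta$. Therefore
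\[
H=\frac{\kappa+2\sin\theta}{r},\qquad |A^\circ|^2=\frac{\kappa^2}{2r^2},\qquad \W=2\pi\chi(\Sigma)+\frac\pi2\int_\gamma\kappa^2ds,
\]
the last by Gauss--Bonnet. We define the \emph{excess}
\[
\E=\frac2\pi(\W-8\pi)=\int_\gamma\kappa^2ds-8m .
\]

Embed $\mathbb H$ in $\R^3$, with inner product $\ip{\cdot}{\cdot}$ of signature $(-,+,+)$, by
\[
X=\frac1{2r}\big(r^2+z^2+1,\;2z,\;r^2+z^2-1\big).
\]
For $n_0=(-1,0,-1)$ and $n_1=(0,1,0)$ we have $\ip X{n_0}=1/r$ and $\ip X{n_1}=z/r$. Let $T=X'$ and let $N$ be the unit normal corresponding to $r\nu$, so that $T'=X+\kappa N$ and $N'=-\kappa T$. Put
\[
Y=\kappa X+2N,\qquad g=\kappa''-\kappa+\tfrac12\kappa^3 .
\]
Differentiating twice gives
\begin{equation}\label{eq:Y}
Y'=\kappa'X-\kappa T,\qquad Y''+\tfrac12\kappa^2Y=gX .
\end{equation}
For a constant vector $n$, the function $\varphi=r\ip Xn$ is a linear combination of $1$, $z$ and $r^2+z^2$, and
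\begin{equation}\label{eq:Yn}
\ip Yn=H\varphi+2\partial_\nu\varphi .
\end{equation}
So $\ip Yn$ is a smooth function on $\Sigma$, and $\ip Y{n_0}=H$. Since $r^2V=H''+\frac12\kappa^2H$, equation \eqref{eq:Y} gives $V=g/r^3$.

\subsection{Crossings}

A \emph{crossing} of $\gamma$ is a pair of parameters, which we take to be $0$ and $L>0$, giving distinct points of the parameter domain with the same image $X_*$. Put $T_*=T(0)$ and $N_*=N(0)$. Let $\omega_*\in(-\pi,\pi]$ be the oriented angle from $T(0)$ to $-T(L)$.

We use geodesic polar coordinates about $X_*$:
\begin{equation}\label{eq:polar}
X=\cosh\rho\,X_*+\sinh\rho\,(\cos\omega\,T_*+\sin\omega\,N_*).
\end{equation}
If $\alpha$ is the oriented angle from $\partial_\rho$ to $T$, then
\begin{equation}\label{eq:frenet}
\rho'=\cos\alpha,\qquad \omega'=\frac{\sin\alpha}{\sinh\rho},\qquad \kappa=\alpha'+\coth\rho\,\sin\alpha .
\end{equation}
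An arc of $\gamma$ between consecutive passages through $X_*$ is a \emph{loop}. An arc between the axis and the first or last passage is a \emph{tail}. Set
\[
\xi=\kappa-2\sin\alpha,\qquad \ee=\xi^2+4(\coth\rho-1)\sin^2\alpha\ \ge0 .
\]

\begin{lemma}\label{lem:squares}
Suppose that $\gamma$ has a crossing and $\E<8$. Then $\gamma$ passes through $X_*$ exactly twice and $\E=\int_\gamma\ee\,ds$. On each tail, $\int\ee\,ds=\int\kappa^2ds$.
\end{lemma}

\begin{proof}
By \eqref{eq:frenet}, $\kappa^2=\ee-4(\cos\alpha)'$. Along a loop $\cos\alpha$ goes from $1$ to $-1$. At the two ends of a tail it has the same limit, because $\gamma$ meets the axis orthogonally. With $j\ge2$ passages there are $j-2+m$ loops, so $\E=\int\ee\,ds+8(j-2)$.
\end{proof}

Thus a sphere has one loop and two tails, while a torus has two loops.

\begin{definition}\label{def:doubling}
The curve $\gamma$ is a \emph{$\mu$-doubling} if it has a crossing with the following properties.
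\begin{itemize}
\item[(i)] The geodesic through $X_*$ with tangent $T_*$ is an upward oriented semicircle with centre $(0,h)$ and radius $R$. In the coordinates $(r,z)$ we have $X_*=(R\sech\tau,\,h+R\tanh\tau)$, and
\[
|R-1|<\mu,\qquad |h|<\mu,\qquad |\tau|<1 .
\]
\item[(ii)] $0<\omega_*<\exp(-\mu^{-2})$ and $\sqrt\E<\mu\,\omega_*$.
\end{itemize}
\end{definition}

Such a crossing is transverse, so being a $\mu$-doubling is an open condition.

\subsection{Notation}

The letters $C,c$, and the constants implied by $O(\cdot)$ and $\asymp$, are positive absolute constants. In particular they do not depend on $\mu$, which is always smaller than a suitable absolute constant. A dot denotes $d/dt$.

\section{Willmore flow and modified elastic flow}

\subsection{Evolution of the curve and the energy}

The flow \eqref{eq:flow} has a unique maximal smooth solution, which depends continuously on the initial data on compact time intervals. By uniqueness it preserves symmetries, and so it preserves surfaces of revolution \cite{Blatt,DMSS}. The profile curve moves by $\partial_tX=-r^{-4}gN$, an elastic flow whose coefficient is singular on the axis. Since $\dot\W=-\frac12\int V^2dA$, we have
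\begin{equation}\label{eq:Edot}
\dot\E=-2\eta^2,\qquad\text{where}\quad \eta^2=\int_\gamma\frac{g^2}{r^4}\,ds=\frac1{2\pi}\int_\Sigma V^2dA .
\end{equation}

We shall use the following results of Kuwert and Sch\"atzle.

\begin{theorem}[{\cite[Theorem 1.2]{KS02}, \cite[Theorem 3.5]{KS01}}]\label{thm:KS}
There are constants $\varepsilon_0,c_0,C_j>0$ such that any Willmore flow $f_t$ of a closed surface in $\R^3$ satisfies the following.
\begin{itemize}
\item[(a)] If $\int_{f_{t_0}^{-1}(B)}|A|^2dA\le\varepsilon_0$ for all balls $B$ of radius $\varrho$, then the flow exists on $[t_0,t_0+c_0\varrho^4]$.
\item[(b)] If this bound holds for one ball $B_\varrho(x)$ at all times in $[t_0-c_0\varrho^4,t_0]$, then $|\nabla^jA|\le C_j\varrho^{-j-1}$ in $B_{\varrho/2}(x)$ at time $t_0$.
\end{itemize}
\end{theorem}

\subsection{Evolution of the area of bounding disks}

Define
\[
a=\frac14\int_\gamma r^2\,dz,\qquad b=\frac34\int_\gamma r^2z\,dz .
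\]
By Stokes' theorem these are weighted signed areas of the region bounded by $\gamma$, closed up along the axis in the case of a sphere. For a doubling, one should picture two thin disks which meet at $X_*$ and point towards the two poles.

\begin{lemma}\label{lem:area}
Let $\F(n)=\int_\gamma g\ip Xn\,ds$. Then
\begin{equation}\label{eq:flux}
\F(n)=\frac12\int_\gamma\kappa^2\ip Yn\,ds,
\end{equation}
and along the Willmore flow we have $\dot a=\frac12\F(n_0)$ and $\dot b=\frac32\F(n_1)$.
\end{lemma}

\begin{proof}
Pair \eqref{eq:Y} with $n$ and integrate. By \eqref{eq:Yn}, $\ip Yn'=O(r)$ at a pole, so there are no boundary terms and \eqref{eq:flux} follows. For $j=0,1$ we have $d(r^2z^jdz)=2rz^j\,dr\wedge dz$, and $\dot rz'-\dot zr'=Vr$. Hence
\[
\frac d{dt}\int_\gamma r^2z^jdz=2\int_\gamma Vr^2z^j\,ds=2\F(n_j).\qedhere
\]
\end{proof}

\section{Necks}

All results in this section concern a single curve.

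\subsection{The shape of loops and tails}

\begin{lemma}\label{lem:shape}
Suppose that $\gamma$ has a crossing and that $\E$ is sufficiently small. On a tail, parametrized by arclength from $X_*$, we have $\rho=s+O(1)$ and
\[
\sup|\sin\alpha|+\|\kappa\|_{L^2}+\|\omega'\|_{L^1}\le C\sqrt\E .
\]
On a loop parametrized by $[0,L]$, let $s_0$ be a maximum point of $\rho$, called the \emph{tip}. Put $\varsigma=\sin\alpha(s_0)=\pm1$ and $\sigma(s)=2\sech(s-s_0)$. Then:
\begin{itemize}
\item[(a)] $\E\ge8e^{-L}$, $s_0=L/2+O(1)$ and $\rho=\min\{s,L-s\}+O(1)$;
\item[(b)] $\|\kappa-\varsigma\sigma\|_{L^2}\le C\sqrt\E$;
\item[(c)] $\omega'=\varsigma w_1+w_2$, where $0\le w_1\le Ce^{-L/2}$, $\int w_1\asymp Le^{-L/2}$ and $\int|w_2|\le C\sqrt\E$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:frenet}, $(\cos\alpha)'=-\sin^2\alpha-\xi\sin\alpha+(\coth\rho-1)\sin^2\alpha$. Hence
\begin{equation}\label{eq:cos}
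-\tfrac32\sin^2\alpha-\tfrac12\ee\ \le\ (\cos\alpha)'\ \le\ -\tfrac12\sin^2\alpha+\tfrac12\ee .
\end{equation}
On a loop, integrating \eqref{eq:cos} gives $1\le\int\sin^2\alpha\le5$. As $\rho\le L/2$, we have $\coth\rho-1\ge2e^{-L}$, so $\E\ge8e^{-L}$. In particular $L$ is large.

Since $\cos\alpha(s_0)=0$, \eqref{eq:cos} gives $\cos\alpha\ge-\frac12$ on $[0,s_0]$. There $1-\cos\alpha\le2\sin^2\alpha$, so $s-10\le\rho\le s$. The same argument applies from the other end, and (a) follows. On a tail, \eqref{eq:cos} gives $\int\sin^2\alpha\le\E$ and $\cos\alpha\ge1-\E/2$, so $\rho=s+O(1)$.

Next consider the interval $[0,12]$ of any arc leaving $X_*$, in either direction. There $\coth\rho-1\ge c$, so $\int_0^{12}(\sin^2\alpha+\kappa^2)\le C\E$. Then \eqref{eq:cos} gives $\cos\alpha\ge\frac12$, and so $\rho\ge s/2$. From $(\sinh\rho\sin\alpha)'=\kappa\sinh\rho\cos\alpha$ and Hardy's inequality we obtain
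\begin{equation}\label{eq:hardy}
|\sin\alpha(s)|\le\int_0^s|\kappa|\quad(s\le12),\qquad \int_0^{12}\frac{\sin^2\alpha}{\rho^2}\,ds\le C\E .
\end{equation}
Outside these end intervals $\rho\ge2$. Lemma \ref{lem:squares} and the Cauchy--Schwarz inequality now give the remaining claims about tails.

On a loop we may assume, after a reflection, that $\varsigma=1$ and $\alpha(s_0)=\pi/2$. The function
\[
\zeta=\alpha'-\sin\alpha=\xi-(\coth\rho-1)\sin\alpha
\]
satisfies $\|\zeta\|_{L^2}\le C\sqrt\E$, by \eqref{eq:hardy}. Let $\bar\alpha=2\arctan e^{s-s_0}$, so that $\bar\alpha'=\sin\bar\alpha=\sigma/2$. Then $\beta=\alpha-\bar\alpha$ vanishes at $s_0$ and solves
\[
\beta'=-\tanh(s-s_0)\beta+O(\beta^2)+\zeta .
\]
Variation of constants gives
\[
|\beta(s)|\le C\Big|\int_{s_0}^se^{-|s-u|}\big(|\zeta|+\beta^2\big)\,du\Big| .
\]
A continuity argument gives $\sup|\beta|\le C\sqrt\E$, and then Young's inequality gives $\|\beta\|_{L^2}\le C\sqrt\E$. As $\kappa=\xi+2\sin\alpha$, this proves (b).

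For (c), take $w_1=\sech(s-s_0)/\sinh\rho$ on $[12,L-12]$ and $w_1=0$ elsewhere. On that interval $w_1\asymp e^{-L/2}$ by (a), and $|w_2|\le C|\beta|e^{-\rho}$. On the two end intervals we use \eqref{eq:hardy}.
\end{proof}

Cutting each loop at its tip divides $\gamma$ into four arcs issuing from $X_*$. We call these the \emph{strands}. On a single strand, $s$ will denote arclength from $X_*$. The proof above also shows that
\begin{equation}\label{eq:local}
\int_0^S\kappa^2ds\le C(S)\,\E\quad\text{on each strand, for each fixed }S\text{ and small }\E .
\end{equation}

\subsection{The area of the disks}

\begin{lemma}\label{lem:doubling}
Let $\gamma$ be a $\mu$-doubling.
\begin{itemize}
\item[(a)] We have $\omega_*\asymp Le^{-L/2}$, and every loop has length $L+O(1)$. Along $\gamma$ we have $|\sin\omega|\le C\omega_*$, $r\asymp e^{-\rho}$ and $|z|\le C$.
\item[(b)] $a=-\omega_*\sinh\tau+O(\mu\omega_*)$ and $b=\omega_*\cosh\tau+O(\mu\omega_*)$.
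\item[(c)] $\int dA=8\pi R^2+o(1)$ and $\int z\,dA=8\pi R^2h+o(1)$, uniformly as $\omega_*\to0$.
\item[(d)] $\int_{f^{-1}(B)}|A|^2dA\le\varepsilon_0$ for every ball $B$ of radius $ce^{-L/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The integral $\int_0^L\omega'$ equals $\omega_*$ modulo $2\pi$. It is small by Lemma \ref{lem:shape}(c), so it equals $\omega_*$. Since $\sqrt\E<\mu\omega_*$, it follows that $\varsigma=1$ and $\omega_*\asymp Le^{-L/2}$. For the second loop of a torus the corresponding angle is $-\omega_*$. So that loop has $\varsigma=-1$, and its length $L_2$ satisfies $L_2e^{-L_2/2}\asymp\omega_*$, whence $L_2=L+O(1)$.

The four strands start with $\omega=0,\ \omega_*,\ \pi+\omega_*,\ \pi$. By Lemma \ref{lem:shape}, the variation of $\omega$ on each strand is at most $C\omega_*$. Since $e^{-L/2}\le C\sqrt\E$, we also have
\begin{equation}\label{eq:omega}
|\omega(s)-\omega(0)|\le C\mu\omega_*(1+s).
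\end{equation}
Pairing \eqref{eq:polar} with $n_0$ and $n_1$ shows that, in the two sectors where $|\sin\omega|\le C\omega_*$,
\begin{equation}\label{eq:rz}
r=R\sech(\tau\pm\rho)\,(1+O(\omega_*)),\qquad z=h+R\tanh(\tau\pm\rho)+O(\omega_*).
\end{equation}
Here $\pm$ is the sign of $\cos\omega$. This proves (a).

(b) We have $d(r^2z^jdz)=2r^3z^j\sinh\rho\,d\rho\wedge d\omega$. In each sector let $\omega_0\in\{0,\pi\}$ be the central direction, and let $P_j=\int_{\omega_0}^\omega2r^3z^j\sinh\rho\,d\omega$. By Stokes' theorem in each sector,
\[
\int_\gamma r^2z^jdz=-\int_\gamma P_j\,d\rho .
\]
(For two tails, join them by an arc $\rho=\mathrm{const}$ and let the constant tend to infinity.) By \eqref{eq:rz},
\[
P_j=(\omega-\omega_0)\Big(2\sech^3(\tau\pm\rho)\tanh^j(\tau\pm\rho)\sinh\rho+O(\mu e^{-2\rho})\Big).
\]
Now apply \eqref{eq:omega}. The strands starting at $\omega=0$ and $\omega=\pi$ contribute $O(\mu\omega_*)$. The strand at $\omega_*$ is traversed inwards and the strand at $\pi+\omega_*$ outwards. So
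\[
\int_\gamma r^2z^jdz=2\omega_*\int_\R\sech^3u\,\tanh^ju\,\sinh(u-\tau)\,du+O(\mu\omega_*).
\]
The last integral is $-2\sinh\tau$ for $j=0$ and $\frac23\cosh\tau$ for $j=1$.

(c) We have $dA=r^2ds\,d\phi$ and $r\le Ce^{-s}$ on each strand. By \eqref{eq:local}, on bounded intervals each strand is $C^1$-close to a half of the semicircle in Definition \ref{def:doubling}. Each half is covered twice, and (c) follows.

(d) The total $\int|A|^2dA=4\W-4\pi\chi(\Sigma)$ is at most $40\pi$. By rotational symmetry, a ball of radius $\varrho$ which is centred at distance $r\ge2\varrho$ from the axis carries at most $C\varrho/r$ of it. On the loops $r\ge ce^{-L/2}$, so it only remains to treat the ends of the tails.

By \eqref{eq:polar}, $\partial_\rho\log r=-1+O(e^{-2\rho})$ in the two sectors. So $\partial_\rho$ is within an angle $Ce^{-\rho}$ of the horizontal direction pointing to the axis. Thus $|\sin\theta|\le C(\sqrt\E+e^{-s})$ on a tail. The Gauss curvature $K$ satisfies $|A|^2=2|A^\circ|^2+2K$ and $K\,dA=\theta'\sin\theta\,ds\,d\phi$. Hence the cap $\{s\ge S\}$ carries at most $C(\E+e^{-2S})$. This is less than $\varepsilon_0/4$ for a suitable fixed $S$, and outside the caps we again have $r\ge ce^{-L/2}$.
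\end{proof}

In particular $\omega_*/2\le b\le2\omega_*$. From now on we write
\[
\ell=\log(1/b),\qquad\text{so that}\qquad L=2\ell+O(\log\ell),\qquad \ell\ge\mu^{-2}-1 .
\]

\subsection{The flux through a neck}

The next result is the central estimate. Part (a) says that any excess beyond $Cb^2/\ell$ is dissipated at a definite rate. Part (b) evaluates the formula of Lemma \ref{lem:area}.

\begin{proposition}\label{prop:static}
For a $\mu$-doubling the following hold.
\begin{itemize}
\item[(a)] $\E\le C(\eta^2+b^2/\ell)$.
\item[(b)] For $n=n_0,n_1$,
\[
\F(n)=-\frac{4m\omega_*}{L}\ip{T_*}n+O\Big(\frac b{L^2}+\frac{\eta^2}b\Big).
\]
\end{itemize}
\end{proposition}

\begin{proof}
For any bounded vector $n$ put $G=g\ip Xn$. Since $r\asymp e^{-\rho}$, we have $|G|\le C|g|r^{-2}e^{-\rho}$, and so
\begin{equation}\label{eq:G}
\int_\gamma(1+\rho)|G|\,ds\le C\eta .
\end{equation}
If $\eta>b$, both claims follow from \eqref{eq:G} and $\E\le b^2$. So assume that $\eta\le b$. Put $\delta=\eta+e^{-L/2}$, and note that $\delta\le Cb$ and $\E\le CL^2e^{-L}$.

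\emph{Step 1: pointwise bounds.} Regard $\kappa$ as a bounded function on $\R$, periodic for a torus. The definition of $g$ gives
\[
\kappa=\tfrac12e^{-|\cdot|}*\big(\tfrac12\kappa^3-g\big),\qquad\text{hence}\qquad |\kappa|+|\kappa'|\le Ce^{-|\cdot|}*\big(|\kappa|^3+|g|\big).
\]
Write $\kappa=\varsigma\sigma+v$ on the loops and $\kappa=v$ on the tails. On $\gamma$ we have $\|v\|_{L^2}^2\le C\E$ and $\|g\|_{L^2}\le C\eta$. If $D$ is the parameter distance to the nearest tip, it follows that
\[
|\kappa|+|\kappa'|\le C\big(e^{-D}+\E\sup|v|+\eta\big).
\]
Since $\sup|v|\le\sup|\kappa|+2$ and $\E$ is small, $\sup|\kappa|\le C$. Therefore
\begin{equation}\label{eq:pointwise}
|\kappa|+|\kappa'|\le
\begin{cases}C(\delta+e^{s-L/2})&\text{on a strand of a loop,}\\ C\delta&\text{on a tail.}\end{cases}
\end{equation}
On a tail, $\kappa$ and $\kappa'$ decay exponentially by smoothness at the pole. Multiplying $g$ by $(1+s)\kappa$ and integrating gives
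\[
\int_0^\infty(1+s)\big(\kappa'^2+\kappa^2-\tfrac12\kappa^4\big)=\tfrac12\kappa(0)^2-\kappa(0)\kappa'(0)-\int_0^\infty(1+s)g\kappa .
\]
Since $|\kappa|\le1$ there and $\int(1+s)g^2\le C\eta^2$, we obtain
\begin{equation}\label{eq:tail}
\int_0^\infty(1+s)\kappa^2ds\le C\delta^2 .
\end{equation}

\emph{Step 2: growth along a strand.} Let $J=\ip Yn$ with $n$ bounded. By \eqref{eq:Y}, $J''+\frac12\kappa^2J=G$, so on any strand
\[
J(s)=J(0)+sJ'(0)+\int_0^s(s-u)\big(G-\tfrac12\kappa^2J\big)\,du .
\]
Put $j=|J|/(1+s)$. By \eqref{eq:G},
\[
j(s)\le|J(0)|+|J'(0)|+C\eta+\int_0^sk(u)j(u)\,du .
\]
Here $k=(s_0-u)\kappa^2$ on a strand of a loop with its tip at $s_0$, and $k=(1+u)\kappa^2$ on a tail. In the first case $\int k\le C+CL\E\le C$ by Lemma \ref{lem:shape}(b). In the second, $\int k\le C$ by \eqref{eq:tail}. Gr\"onwall's inequality gives
\begin{equation}\label{eq:growth}
|J(s)|\le C\big(|J(0)|+|J'(0)|+\eta\big)(1+s).
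\end{equation}

\emph{Step 3: proof of} (a). By Lemma \ref{lem:squares} and \eqref{eq:tail}, the tails contribute at most $C\delta^2$ to $\E$. Consider a strand of a loop. For $s\le12$, \eqref{eq:pointwise} and \eqref{eq:hardy} give $\ee\le C\delta^2$. For $s\ge12$, use $n=-X_*$, for which
\[
J=\kappa\cosh\rho-2\sinh\rho\sin\alpha=\xi\sinh\rho+\kappa e^{-\rho}.
\]
Here $J(0)=\kappa(0)$ and $J'(0)=\kappa'(0)$ are $O(\delta)$. So \eqref{eq:growth} and \eqref{eq:pointwise} give $|\xi|\le C\delta(1+s)e^{-s}$. Since $2\sin\alpha=\kappa-\xi$, we also get
\[
e^{-\rho}|\sin\alpha|\le C\big(\delta e^{-s}+e^{-L/2}\big).
\]
Thus $\E\le C(\delta^2+Le^{-L})$. As $b\asymp Le^{-L/2}$, this is (a).

\emph{Step 4: proof of} (b). We have $\ip X{N_*}=\sinh\rho\sin\omega=O(\omega_*e^\rho)$, so $|\F(N_*)|\le Cb\eta\le Cb^2$. Hence it suffices to treat bounded vectors $n$ in the span of $X_*$ and $T_*$.

Return to the original parameter on $\gamma$. We have $N(0)=N_*$ and $N(L)=\sin\omega_*\,T_*-\cos\omega_*\,N_*$. By \eqref{eq:Y} and \eqref{eq:pointwise}, $J'(0)$ and $J'(L)$ are $O(\delta)$, and
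\begin{equation}\label{eq:ends}
J(0)=O(\delta),\qquad J(L)=2\sin\omega_*\ip{T_*}n+O(\delta).
\end{equation}
So $|J|\le Cb(1+s)$ on every strand, by \eqref{eq:growth}. By \eqref{eq:tail}, the tails contribute $O(b^3)$ to \eqref{eq:flux}.

On the loop $[0,L]$ put $x=s-s_0$. The equation $u''+\frac12\sigma^2u=0$ has the solutions $\tanh x$ and $x\tanh x-1$. As $s_0=L/2+O(1)$, the solution with $u(0)=u(L)=1$ is
\[
u=p_1(x\tanh x-1)+p_2\tanh x,\qquad p_1=\frac2L+O(L^{-2}),\quad p_2=O(L^{-1}).
\]
Then $\psi=1-u$ vanishes at both ends and solves $\psi''+\frac12\sigma^2\psi=\frac12\sigma^2$. It satisfies
\[
|\psi|\le \frac{C(1+\rho)}L,\qquad \psi'(0)=\frac2L+O(L^{-2}),\qquad\psi'(L)=-\frac2L+O(L^{-2}).
\]
Green's identity for $\psi$ and $J$ gives
\[
\frac12\int_0^L\kappa^2J=\psi'(L)J(L)-\psi'(0)J(0)+\int_0^L\psi G+\frac12\int_0^L(1-\psi)(\kappa^2-\sigma^2)J .
\]
The third term is $O(\eta/L)$ by \eqref{eq:G}. The fourth is $O(\sqrt\E\,bL)=O(b/L^2)$ by Lemma \ref{lem:shape}(b). Using \eqref{eq:ends} and $e^{-L/2}\le Cb/L$, we find
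\[
\frac12\int_0^L\kappa^2J=-\frac{4\omega_*}L\ip{T_*}n+O\Big(\frac b{L^2}+\frac\eta L\Big).
\]
The second loop of a torus has length $L+O(1)$ and the same two endpoint values of $J$, so the same formula holds for it. Finally, $2\eta/L\le b/L^2+\eta^2/b$.
\end{proof}

\section{Long-time behaviour}

\subsection{Keeping the necks open}

For a doubling set
\[
q=\E/b^2,\qquad y=a/b .
\]
By Lemma \ref{lem:doubling}, $q\le4\mu^2$ and $y=-\tanh\tau+O(\mu)$. Note that $\ell$, $q$ and $y$ do not depend on the choice of crossing, and that they are smooth in time along the flow.

\begin{lemma}\label{lem:ode}
There is an absolute constant $K$ such that, whenever a solution $\gamma_t$ of the flow is a $\mu$-doubling,
\begin{gather}
\dot q\le-cq+\frac C\ell,\label{eq:q}\\
\frac d{dt}(\ell-Kq)\ge\frac{3m-C\mu}\ell,\qquad \frac d{dt}(\ell+Kq)\le\frac{3m+C\mu}\ell,\label{eq:l}\\
\frac d{dt}(y-Kq)\ge\frac{4my-C\mu}\ell,\qquad \frac d{dt}(y+Kq)\le\frac{4my+C\mu}\ell .\label{eq:y}
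\end{gather}
\end{lemma}

\begin{proof}
We have $\ip{T_*}{n_0}=\sinh\tau+O(\mu)$, $\ip{T_*}{n_1}=\cosh\tau+O(\mu)$ and $L=2\ell(1+O(\mu))$. Lemma \ref{lem:area}, Lemma \ref{lem:doubling}(b) and Proposition \ref{prop:static}(b) give
\[
\Big|\dot a-\frac m\ell a\Big|+\Big|\dot b+\frac{3m}\ell b\Big|\le C\Big(\frac{\mu b}\ell+\frac{\eta^2}b\Big).
\]
Hence, for some absolute constant $K$,
\begin{equation}\label{eq:raw}
\Big|\dot\ell-\frac{3m}\ell\Big|+\Big|\dot y-\frac{4m}\ell y\Big|\le\frac{C\mu}\ell+K\frac{\eta^2}{b^2}.
\end{equation}
By \eqref{eq:Edot}, \eqref{eq:raw} and $q\le4\mu^2$,
\[
\dot q=-\frac{2\eta^2}{b^2}+2q\dot\ell\le-\frac{\eta^2}{b^2}+\frac{Cq}\ell .
\]
Proposition \ref{prop:static}(a) says that $\eta^2/b^2\ge cq-1/\ell$, which gives \eqref{eq:q}. The last display also gives $\eta^2/b^2\le-\dot q+C\mu/\ell$. Inserting this in \eqref{eq:raw} proves \eqref{eq:l} and \eqref{eq:y}.
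\end{proof}

Now fix $\mu$ so small that $Kq\le\frac1{10}$ for all $\mu$-doublings and $C\mu\le\frac1{10}$ in \eqref{eq:l} and \eqref{eq:y}.

\begin{proposition}\label{prop:trap}
For all sufficiently small $\mu_1\in(0,\mu)$ the following holds. Let $\gamma_0$ be a $\mu_1$-doubling. Let $[0,t_1)$ be the maximal interval on which its flow exists and is a $\mu$-doubling. Then $\int_0^{t_1}\eta\,dt<\infty$. Moreover, if $|y|\le\frac12$ on $[0,t_1)$, then $t_1=\infty$.
\end{proposition}

\begin{proof}
Let $\ell_0=\ell(0)\ge\mu_1^{-2}-1$. Integrating \eqref{eq:l} on $[0,t_1)$ gives
\begin{equation}\label{eq:lbounds}
\sqrt{(\ell_0-1)^2+t}\ \le\ \ell(t)\ \le\ \ell_0+1+Ct .
\end{equation}
By \eqref{eq:q}, $q\le\max\{q(0),C/\ell_0\}\le C\mu_1^2$. So, if $\mu_1$ is small, then
\[
\sqrt\E\le\tfrac12\mu\omega_*,\qquad \omega_*\le\tfrac12\exp(-\mu^{-2})\qquad\text{on }[0,t_1).
\]
Next, $\eta\le b+\eta^2/b$. Since $0<\sqrt\E\le b$, \eqref{eq:Edot} gives $\eta^2/b\le-\frac d{dt}\sqrt\E$. With \eqref{eq:lbounds} this yields
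\[
\int_0^{t_1}\eta\,dt\le C\ell_0e^{-\ell_0}.
\]
Along the flow,
\begin{equation}\label{eq:moments}
\Big|\frac d{dt}\int dA\Big|+\Big|\frac d{dt}\int z\,dA\Big|\le C\int|V|(1+|H|)\,dA\le C\eta .
\end{equation}
Together with Lemma \ref{lem:doubling}(c), this gives $|R-1|\le\mu/2$ and $|h|\le\mu/2$ on $[0,t_1)$, if $\mu_1$ is small. If $|y|\le\frac12$, then also $|\tau|\le\frac34$.

Suppose that $|y|\le\frac12$ on $[0,t_1)$ and that $t_1<\infty$. By \eqref{eq:lbounds}, $L$ is bounded above and $\omega_*$ is bounded away from zero. By Lemma \ref{lem:doubling}(d) and Theorem \ref{thm:KS}(a), the flow extends smoothly past $t_1$.

Along a sequence of times tending to $t_1$, the points $X_*$ converge in $\mathbb H$ and the two crossing parameters converge. Their limits are distinct, since the two tangent vectors are nearly opposite. The limiting crossing satisfies the improved inequalities above, so $\gamma_{t_1}$ is a $\mu$-doubling. This condition is open, which contradicts the maximality of $t_1$.
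\end{proof}

\subsection{Initial data}

\begin{lemma}\label{lem:data}
For every small $\mu_1>0$ there is a continuous family $\gamma^\lambda$, $\lambda\in[-\frac12,\frac12]$, of $\mu_1$-doublings with $y=-\tanh\lambda+O(\mu_1)$. For a torus, $\gamma^0$ has the symmetry in Theorem \ref{thm:many}(b).
\end{lemma}

\begin{proof}
Fix a smooth function $\vartheta:[0,\infty)\to[0,1]$ which vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. For $L$ large, define
\[
\alpha(s)=2\vartheta(s)\arctan e^{s-L/2}\quad\text{for }0\le s\le L/2,\qquad\alpha(L-s)=\pi-\alpha(s).
\]
This is smooth on $[0,L]$. Define $\rho$ and $\omega$ by the first two equations in \eqref{eq:frenet}, with $\rho(0)=\omega(0)=0$. Then $\rho(L)=0$, and we obtain a loop which is geodesic near both ends. It has $\rho=\min\{s,L-s\}+O(1)$, and so $\omega_*=\omega(L)\asymp Le^{-L/2}$.

The function $\alpha'-\sin\alpha$ is $O(e^{-L/2})$ and is supported in $[1,2]\cup[L-2,L-1]$. Also $e^{-\rho}\sin\alpha=O(e^{-L/2})$, and $\ee=0$ where $\rho\le1$. Hence $\int\ee\,ds\le CLe^{-L}$.

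For a sphere, prolong both ends as geodesic rays, which rotate to round caps. For a torus, follow the loop by its image under the reflection $\omega\mapsto\pi+\omega_*-\omega$. In both cases we get a smooth curve with $\sqrt\E\le C\omega_*/\sqrt L$.

Finally, move this curve by an orientation-preserving isometry of $\mathbb H$, so that $X_*=(\sech\lambda,\tanh\lambda)$ and the direction $\omega=\omega_*/2$ points upwards along the unit semicircle. Then $R-1$, $h$ and $\tau-\lambda$ are $O(\omega_*)$, and the claims follow for $L$ large. When $\lambda=0$, the reflection used for the torus is $z\mapsto-z$.
\end{proof}

\subsection{Convergence and rates}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:many}]
Take $\mu_1$ so small that Proposition \ref{prop:trap} applies and all $\mu_1$-doublings have $\W<8\pi+\varepsilon$.

\emph{Long-time existence.} Consider the path of Lemma \ref{lem:data}, or any sufficiently close path. Let $\Omega_+$ be the set of $\lambda$ for which $y-Kq>\frac14$ at some time in $[0,t_1)$. Let $\Omega_-$ be the set for which $y+Kq<-\frac14$ at some such time.

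By \eqref{eq:y}, either inequality persists until $t_1$ once it holds, so the two sets are disjoint. They are open by continuous dependence on the initial data. Since $\tanh\frac12>0.46$, we have $\mp\frac12\in\Omega_\pm$. Therefore some $\lambda$ lies in neither set. For this $\lambda$ we have $|y|\le\frac14+Kq<\frac12$ on $[0,t_1)$, so $t_1=\infty$ by Proposition \ref{prop:trap}.

For a torus with the symmetry in Theorem \ref{thm:many}(b) we have $a=0$, and the flow preserves this symmetry. So $t_1=\infty$ for every $\mu_1$-doubling in that class. These form a non-empty open subset of the class.

It remains to prove (b)--(d) of Theorem \ref{thm:main} whenever $t_1=\infty$, up to translation and dilation.

\emph{The limit.} By \eqref{eq:lbounds} and \eqref{eq:q}, $\ell\to\infty$ and $q\to0$. Thus $\omega_*\to0$ and $\sqrt\E/\omega_*\to0$. By \eqref{eq:moments}, the integrability of $\eta$ and Lemma \ref{lem:doubling}(c), the parameters $R$ and $h$ converge. After translating and parabolically rescaling the flow, we may assume that $R\to1$ and $h\to0$. (In the symmetric class $\int z\,dA=0$, so no translation is needed.) This does not affect $\E$, $\omega_*$ or $\tau$. Hence, for every $\mu'>0$, the curve $\gamma_t$ is a $\mu'$-doubling for all large $t$.

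By \eqref{eq:local}, on bounded intervals the strands are $C^1$-close to the unit semicircle, and together they cover it twice. The part $\{s\ge S\}$ of the strands has area at most $Ce^{-2S}$. This gives the varifold convergence. Away from the axis, $\int|A|^2dA$ is small on balls of a fixed radius, as in the proof of Lemma \ref{lem:doubling}(d). So the convergence there is smooth, by Theorem \ref{thm:KS}(b). This proves (b).

\emph{The rates.} Apply \eqref{eq:l} with $\mu'$ in place of $\mu$ and let $\mu'\to0$. We obtain $\ell^2/t\to6m$, and so
\[
L/2=(1+o(1))\sqrt{6mt}.
\]
By \eqref{eq:l}, $\ell$ changes by $O(1)$ on unit time intervals, and hence so does $L$. Lemma \ref{lem:doubling}(d) and Theorem \ref{thm:KS}(b) give
\begin{equation}\label{eq:curv}
|\nabla^jA|\le C_je^{(j+1)L/2}\qquad\text{for large }t .
\end{equation}
At a minimum of $r$ on a loop we have $|\sin\theta|=1$, so $|A|\ge1/r\ge ce^{L/2}$ there. Hence $\max|A|\asymp e^{L/2}$. Since also $8e^{-L}\le\E\le b^2$, we obtain (d).

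\emph{The necks.} The tip of each loop tends to a pole of the unit sphere, by \eqref{eq:rz}. Translate along the axis and dilate so that the tip is $(1,0)$. These maps are isometries of $\mathbb H$, and the dilation factor is $\asymp e^{L/2}$.

At the tip, $\partial_\rho$ tends to the horizontal direction pointing to the axis, so $\theta(s_0)\to\pi+\varsigma\pi/2$ modulo $2\pi$. By Lemma \ref{lem:shape}(b), $\kappa(s_0+x)\to2\varsigma\sech x$ in $L^2_{\mathrm{loc}}$. Therefore the solutions of $\theta'=\kappa+\sin\theta$ converge locally uniformly to the solution with $\sin\theta=-\varsigma\sech x$. For this solution $H=0$, so the limit is the catenoid. The convergence is smooth by \eqref{eq:curv}. This proves (c).
\end{proof}

\section{Avoidable singularities}

We use the following consequence of \cite[Theorem 1.2]{MBS} and of the theorem of Seidel quoted after it. Let $f$ be an immersed sphere with $4\pi<\W(f)\le12\pi$ which is joined to an embedded sphere by a regular homotopy without triple points. Then a regular homotopy leads from $f$ to a round sphere, with energy less than $\W(f)$ at all positive times.

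\begin{proof}[Proof of Corollary \ref{cor:avoid}]
Take $m=1$ and let $\gamma^\lambda$ be a curve from Lemma \ref{lem:data} whose flow is as in Theorem \ref{thm:main}, up to translation and dilation. This flow does not converge smoothly, so it develops a singularity. We must join $\gamma^\lambda$ to an embedded sphere without creating triple points.

Letting $\lambda$ go to $0$ changes the curve by isometries of $\mathbb H$, which creates no triple points. The curve $\gamma^0$ is symmetric under inversion in the unit semicircle, and along it
\[
z/r=\sinh\rho\,\cos(\omega-\omega_*/2).
\]
Between the initial pole and the tip this function has positive derivative. On the tail this is clear, since the tail is a geodesic ray. On the loop it holds because $\rho$ increases while $\omega$ rises from $0$ to $\omega_*/2$.

So the surface consists of two radial graphs $|x|=e^{\pm w}$ over a closed spherical cap, joined along the boundary of the cap, and $w>0$ at interior points near that boundary. Choose $\tilde w$ smooth and positive in the interior of the cap, and equal to $w$ near the boundary. The linear interpolation from $w$ to $\tilde w$ gives a regular homotopy to an embedded sphere. At each stage every ray from the origin meets the surface at most twice, so there are no triple points.
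\end{proof}

\end{document}
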